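\documentclass[reqno,11pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}
\newcommand{\R}{\mathbb{R}}
\newcommand{\id}{\mathbf{1}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diag}{diag}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{remarks}[theorem]{Remarks}
\numberwithin{equation}{section}

\begin{document}
\title{Cwikel's bound with constant one}
\author{Claude}
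\date{Autonomous unpublished manuscript}

\begin{abstract}
The Cwikel--Lieb--Rozenblum (CLR) inequality bounds the number of bound states of a Schr\"odinger operator by a multiple of the classical phase-space volume. For general potentials the multiple exceeds one in every dimension. For potential wells $-h\id_\Omega$, Berezin's convexity argument gives a multiple larger than $e$.

We prove that in all sufficiently high dimensions the multiple is exactly one for every convex well, whatever its shape and depth. This is false in dimensions three, four and five. The result covers fractional and polyharmonic kinetic energies, and it gives the sharp constant in Cwikel's singular value estimate for characteristic functions of convex sets and radially decreasing symbols in weak $L^p$, $p\ge25$. The proof combines a sum rule, whose error decreases with the dimension, with a square function estimate for an operator that absorbs near the rim of the well.
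\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

We ask when the classical phase-space volume is itself an upper bound for the number of bound states, with no factor in front. Let $P=-i\nabla$ on $\R^d$, $d\ge3$, and let $N(H)$ be the number of negative eigenvalues of $H$. Cwikel, Lieb and Rozenblum \cite{Cw,Li,Ro} proved that
\begin{equation}\label{eq:CLR}
N(P^2+V)\le C_{0,d}\,\frac{|B_1^d|}{(2\pi)^d}\int_{\R^d}V_-(x)^{d/2}\,dx ,
\end{equation}
where $B_1^d$ is the unit ball. Weyl's law forces $C_{0,d}\ge1$, and in fact $C_{0,d}>1$ in every dimension; see \cite{GGM} and the survey \cite{Fr}.

Hundertmark, Kunstmann, Ried and Vugalter \cite{HKRV} start from the expectation that semiclassical bounds improve as the dimension grows. They recast Cwikel's proof and obtain $C_{0,d}\le5.621$ for $d\ge9$. Carvalho Corso and Ried \cite{CR} solved the variational problem behind that method and showed that its limit as $d\to\infty$ is about $5.343$. For a well $V=-\lambda\id_\Omega$, Berezin's convexity argument \cite{Be}, in the form given by Laptev \cite{La}, yields the factor $(d/(d-2))^{d/2}$, which decreases to $e$. We remove the factor altogether for convex wells.

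\begin{theorem}\label{thm:main}
There is an absolute constant $d_0$ such that for all $d\ge d_0$, all bounded open convex sets $\Omega\subset\R^d$ and all $\lambda>0$,
\begin{equation}\label{eq:main}
N(P^2-\lambda\id_\Omega)\le N^{\rm cl}(\lambda,\Omega):=\frac{|B_1^d|}{(2\pi)^d}\,\lambda^{d/2}|\Omega| .
\end{equation}
\end{theorem}

\begin{remarks}
(i) By Weyl's law the constant in \eqref{eq:main} is optimal for each $\Omega$. A restriction on $d$ is necessary. A spherical well of radius $r$ binds once $r\sqrt\lambda$ exceeds the first positive zero of $J_{d/2-2}$, and this violates \eqref{eq:main} for $d=3,4,5$. Table~\ref{tb} compares the bounds on $N/N^{\rm cl}$.

\begin{table}[ht]
\begin{tabular}{|c|c|c|c|}
\hline
$d$ & all potentials \cite{Li,CR} & all wells \cite{Be,La} & convex wells\\ \hline
$3$ & $\le6.870$ & $\le5.197$ & supremum $\ge3.64$\\
$4$ & $\le6.034$ & $\le4$ & supremum $\ge1.91$\\
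$5$ & $\le5.889$ & $\le3.587$ & supremum $\ge1.15$\\
large & limit $5.343$ & limit $e$ & supremum $=1$\\ \hline
\end{tabular}
\vskip1ex
\caption{}\label{tb}
\end{table}

(ii) Raising the wall of the well to infinity lowers the count. So \eqref{eq:main} implies P\'olya's inequality for the Dirichlet Laplacian on $\Omega$. That inequality is known for tiling domains \cite{Po} and balls \cite{FLPS}, and a proof for simply connected planar domains is given in \cite{TW}. For convex domains, Frank and Larson \cite{FL} proved the semiclassical bound for Riesz means of some order below one. The bound for wells is the stronger statement: it fails for balls in dimensions where P\'olya's inequality holds.

(iii) We do not determine $C_{0,d}$ for general potentials, and we do not treat arbitrary measurable wells. The number $d_0$ is effective but large, and we have not computed it.
\end{remarks}

The same proof treats other orders and gives a negative boundary term. We write $P^{2\alpha}=(-\Delta)^\alpha$, and $|\partial\Omega|$ for the surface area.

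\begin{theorem}\label{thm:poly}
There are absolute constants $d_0$ and $c>0$ such that for $d\ge d_0$, $0<\alpha\le d/25$, $\lambda>0$ and every bounded open convex $\Omega\subset\R^d$,
\[
N(P^{2\alpha}-\lambda^\alpha\id_\Omega)\le N^{\rm cl}(\lambda,\Omega)\Bigl(1-c\min\Bigl\{1,\sqrt{\tfrac d\lambda}\,\frac{|\partial\Omega|}{|\Omega|}\Bigr\}\Bigr).
\]
\end{theorem}

Theorem~\ref{thm:main} is the case $\alpha=1$. In terms of singular values $s_n$ and the norm $\|g\|_{p,\rm w}^p=\sup_tt^p|\{|g|>t\}|$, we obtain Cwikel's inequality with the semiclassical constant.

\begin{corollary}\label{cor:cwikel}
Let $d\ge d_0$ and $p\ge25$. If $\Omega$ is bounded, open and convex, and $|g|$ is a nonincreasing radial function, then
\[
\sup_n\ n\,s_n\bigl(\id_\Omega(x)g(P)\bigr)^p\le(2\pi)^{-d}\,|\Omega|\,\|g\|_{p,\rm w}^p .
\]
\end{corollary}

Indeed, $|g(\xi)|\le\|g\|_{p,\rm w}(|B_1^d||\xi|^d)^{-1/p}$, so this is Theorem~\ref{thm:poly} with $\alpha=d/p$ and the Birman--Schwinger principle. For deep wells convexity is not needed.

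\begin{theorem}\label{thm:lip}
Let $d\ge d_0$ and let $\Omega\subset\R^d$ be a bounded Lipschitz domain. The inequality of Theorem~\ref{thm:poly} holds for all $0<\alpha\le d/25$ and all $\lambda\ge\lambda_0(\Omega)$.
\end{theorem}

No hypothesis on the billiard flow enters. The remainder estimates for rough domains in \cite{NS,JL} contain a logarithm, which is larger than the boundary term. Avoiding that logarithm, with constants independent of $d$, is the main difficulty.

The paper is organized as follows. Section~\ref{sec:soft} replaces the well by a soft one and states the central estimate, Theorem~\ref{thm:scale}. Its proof occupies Sections~\ref{sec:abs}--\ref{sec:square}. Section~\ref{sec:gain} extracts the boundary term, and Section~\ref{sec:convex} finishes the proofs of the theorems above. Two elementary bounds are proved in the appendix.

\section{The softening trick}\label{sec:soft}

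From now on $d\ge40$. We write $\|\cdot\|_1$ and $\|\cdot\|_2$ for the trace and Hilbert--Schmidt norms, and $n(s;A)$ for the number of eigenvalues of $A\ge0$ above $s$. Constants $C,c>0$ never depend on $d$ or $\Omega$.

After rescaling $\Omega$ we may take $\lambda=d/2$. Set
\[
E=E(\xi)=\frac d2\log\frac{2|\xi|^2}{d},\qquad \varpi=\frac{|B_1^d|}{(2\pi)^d}\Bigl(\frac d2\Bigr)^{d/2}.
\]
Then $N^{\rm cl}=\varpi|\Omega|$, and
\begin{equation}\label{eq:dos}
\int_{\R^d}h(E(\xi))\,\frac{d\xi}{(2\pi)^d}=\varpi\int_\R h(E)\,e^E\,dE .
\end{equation}
Functions of $\xi$ or $E$ also denote Fourier multipliers, and $\check h$ is the convolution kernel of $h$. All kinetic energies will be compared with the single symbol
\[
\sigma(E)=\frac{2}{e^{E/4}+e^{5E/4}}=\frac{e^{-3E/4}}{\cosh(E/2)} .
\]

\begin{lemma}\label{lem:jensen}
If $0<\alpha\le d/25$, then $N(P^{2\alpha}-(d/2)^\alpha\id_\Omega)\le n(1;\id_\Omega\sigma(E)\id_\Omega)$.
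\end{lemma}

\begin{proof}
Let $\theta=2\alpha/d\le2/25$. By the Birman--Schwinger principle the left side equals $n(1;\id_\Omega e^{-\theta E}\id_\Omega)$. With $\ell=-\sigma'/\sigma=\frac34+\frac12\tanh\frac E2$ we have
\[
\sigma''/\sigma=2\ell^2-\tfrac32\ell+\tfrac5{16}\ge\tfrac2{25}\ell\ge\theta\ell .
\]
Hence $\sigma$ is a convex function of $e^{-\theta E}$, and $\sigma-1\ge\frac3{4\theta}(e^{-\theta E}-1)$. Apply the min-max principle in $L^2(\Omega)$.
\end{proof}

\begin{remark}
Also $\sigma-1\ge-\frac34E\ge\frac3{4\theta}(1-e^{\theta E})$ for every $\theta>0$. Our bounds therefore hold for the Dirichlet restriction of $P^{2\alpha}$ to $\Omega$ for every $\alpha>0$. In dimensions one and two the fractional P\'olya inequality can fail \cite{KLS}.
\end{remark}

Let $\Omega$ be any nonempty bounded open set. Let $m$ be the signed distance to $\partial\Omega$, negative in $\Omega$, and define
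\[
\kappa=d^{1/6},\qquad f=e^{-\kappa m_+},\qquad \omega=e^{-\kappa m_-},\qquad w=f\omega=e^{-\kappa|m|}.
\]
The soft well $f\ge\id_\Omega$ satisfies $|\nabla f|\le\kappa w$, and $|\nabla w|\le\kappa w$. For $h\in L^1(\R^d)$ the operator $A_h=f^{1/2}h(P)f^{1/2}$ is trace class. Put
\[
\N(\mu)=n\bigl(1;A_{\sigma(E-\mu)}\bigr),\qquad \W=\varpi\int_{\R^d}w^{1/2}\,dx .
\]
Since $f\ge\id_\Omega$, we have $n(1;\id_\Omega\sigma(E)\id_\Omega)\le\N(0)$. Semiclassically $\N(\mu)$ is proportional to $e^\mu$. This remains true up to the phase-space volume of a thin layer.

\begin{theorem}\label{thm:scale}
For every $M\ge1$ there are $C_M$ and $d_M$ such that for $d\ge d_M$ and every $\Omega$,
\[
|e^{-\mu}\N(\mu)-\N(0)|\le C_M\W\qquad\text{for }|\mu|\le M .
\]
\end{theorem}

The layer in $\W$ has thickness $d^{-1/6}$. Berezin's inequality, which controls averages of $\N$, has a deficit corresponding to a layer of thickness one. Theorem~\ref{thm:scale} will transfer this deficit from the average to $\N(0)$.

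In Sections~\ref{sec:abs}--\ref{sec:square} and in the appendix, constants may depend on $M$, and $\mu\le M$.

\section{The absorbing layer}\label{sec:abs}

Let $z=\mu+i\eta$ with $0\le\eta\le1$, and set
\[
S=\sigma(E-z),\qquad \dot S=\partial_zS,\qquad A=A_S,\qquad q=1+i\omega,\qquad Q=fq .
\]
Then $\eta/4\le\arg S\le5\eta/4$, $|\dot S|\le C|S|$ and $|1-Q|\le\omega$. We use the operators
\begin{gather*}
R=(1-qA)^{-1},\qquad \tilde R=(1-Aq)^{-1},\qquad T=Rq,\\
K=\omega^{1/2}AR\,\omega^{1/2},\qquad K_h=\omega^{1/2}\tilde RA_hR\,\omega^{1/2},\qquad Y=|S|^{1/2}f^{1/2}R\,\omega^{1/2}.
\end{gather*}
Our symbols are even. Thus $\tilde R$ is the transpose $R^t$, and $K$, $K_h$ equal their transposes. A prime on these objects denotes $\partial_z$, so $K'=K_{\dot S}$. Finally, let $\rho=(\omega+\eta)^{1/2}$.

\begin{lemma}\label{lem:res}
The operator $1-qA$ is invertible, also for $\eta=0$. We have
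\begin{gather}
\|K\|\le1,\qquad \|K\|_2^2+\tfrac\eta5\|Y\|_2^2\le|\tr K|,\qquad \eta\|Y\|^2\le5,\label{eq:res1}\\
\|\rho R\rho\|+\|\rho T\rho\|\le C,\qquad \eta\,|\tr K|\le Ce^\mu\W.\label{eq:res2}
\end{gather}
\end{lemma}

\begin{proof}
For $\chi\in L^2$ let $u=A\chi$, $\phi=\chi-qu$ and $a=\||S|^{1/2}f^{1/2}\chi\|^2$. Then
\[
\la\phi,u\ra=\la\chi,A\chi\ra-\|u\|^2+i\|\omega^{1/2}u\|^2,
\]
and therefore
\begin{equation}\label{eq:energy}
\im\la\phi,u\ra\ge\tfrac\eta5a+\|\omega^{1/2}u\|^2,\qquad \|u\|^2\le a+|\la\phi,u\ra| .
\end{equation}
If $\phi=0$, then $u=0$ because $\omega>0$, and so $\chi=0$. As $A$ is compact, $1-qA$ is invertible, and $u=AR\phi$.

Taking $\phi$ in the range of $\omega^{1/2}$ gives $\im K\ge K^*K+\frac\eta5Y^*Y$, which implies \eqref{eq:res1}. From \eqref{eq:energy} we also get $\|\rho u\|^2\le7|\la\phi,u\ra|$, so $\|\rho AR\rho\|\le7$. Since $R=1+qAR$, the first bound in \eqref{eq:res2} follows. For the second, use \eqref{eq:dos} to get
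\[
|\tr K|\le\|w^{1/2}|S|^{1/2}\|_2\|Y\|_2\le C(e^\mu\W)^{1/2}\|Y\|_2,
\]
and apply \eqref{eq:res1}.
\end{proof}

In particular, all these operators are holomorphic in $z$ near the closed strip $0\le\eta\le1$. Let $\varphi(z)=\log\det(1-qA)$, with the branch that tends to $0$ as $\mu\to-\infty$. The next lemma is a variant of Pleijel's Tauberian inequality \cite{Pl}, with the strength of the absorption as spectral parameter; compare also \cite{Pu}.

\begin{lemma}\label{lem:count}
For real $\mu$ we have $|\N(\mu)+\pi^{-1}\im\varphi(\mu)|\le|\tr K(\mu)|$.
\end{lemma}

\begin{proof}
The nonzero eigenvalues of $A\ge0$ increase strictly with $\mu$, and $\N$ is left continuous. So we may assume that $1$ is not an eigenvalue.

For $t>0$ the operator $1-A-itA^{1/2}\omega A^{1/2}$ is invertible by the argument above, and its spectrum lies in the closed lower half-plane. Take the trace of its logarithm, with the cut along the positive imaginary axis. This is continuous in $(\mu,t)$, equals $\varphi(\mu)$ at $t=1$, and has imaginary part $-\pi\N(\mu)$ at $t=0$.

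Let $k_j$ be the eigenvalues of the self-adjoint operator $K^0=\omega^{1/2}A(1-A)^{-1}\omega^{1/2}$. The determinant factors as $\det(1-A)\det(1-itK^0)$, and $K=K^0(1-iK^0)^{-1}$. Hence
\[
\im\varphi=-\pi\N-\sum_j\arctan k_j,\qquad \tr K=\sum_j\frac{k_j+ik_j^2}{1+k_j^2}.
\]
Now use $|\arctan k-k/(1+k^2)|\le\frac\pi2k^2/(1+k^2)$ and $\frac1\pi+\frac12<1$.
\end{proof}

\section{The connection with sum rules}\label{sec:sum}

A shift of the momentum leaves the determinant unchanged. Differentiating twice and summing over the $d$ directions gives a differential equation in $\mu$ with a small error. This is a determinant version of the sum rules of Harrell and Stubbe \cite{HS,St}. Define
\[
Z=e^{-2E/d}\dot S=\frac{d}{2|\xi|^2}\dot S,\qquad U=\tr(A_ZT),\qquad B=K_Z .
\]

We need the identity for matrices as well. In the next lemma $S=\diag\bigl(\sigma(E-\mu-i\eta_j)\bigr)$ with $|\eta_j|\le1$, and $\dot S=\partial_\mu S$. The function $q$ is bounded and matrix-valued, and $Q=fq$ is Lipschitz with
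\[
\partial_kQ=w\,a_k,\qquad \sum_k\|a_k(x)\|^2\le C\kappa^2 .
\]
The other operators are defined by the same formulas as before.

\begin{lemma}\label{lem:sum}
If $1-qA$ is invertible, then
\[
\partial_\mu U-\Bigl(1-\frac2d\Bigr)U=\frac1d\sum_{k=1}^d\tr(Ba_kBa_k).
\]
The right side is at most $Cd^{-2/3}\|B\|_2^2$ in absolute value.
\end{lemma}

\begin{proof}
We have $S\in W^{2,1}(\R^d)$, so $b\mapsto A_{S(\cdot+b)}$ is twice differentiable in trace norm. Conjugation by $e^{ib\cdot x}$ shows that $\det(1-qA_{S(\cdot+b)})$ does not depend on $b\in\R^d$. Apply $\Delta_b$ to its logarithm at $b=0$:
\begin{equation}\label{eq:boost}
\tr(A_{\Delta S}T)+\sum_k\tr(A_{\partial_kS}TA_{\partial_kS}T)=0 .
\end{equation}
A direct computation gives $\partial_kS=-2\xi_kZ$ and $\Delta S=2d\bigl(\partial_\mu Z-(1-\frac2d)Z\bigr)$.

Let $t(\xi,\xi')=\la f^{1/2}e^{i\xi\cdot x},Tf^{1/2}e^{i\xi'\cdot x}\ra$, a bounded matrix kernel. The sum in \eqref{eq:boost} equals
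\[
\iint4\,\xi\cdot\xi'\,\tr\bigl[Z(\xi)t(\xi,\xi')Z(\xi')t(\xi',\xi)\bigr]\frac{d\xi\,d\xi'}{(2\pi)^{2d}} .
\]
Write $4\xi\cdot\xi'=2|\xi|^2+2|\xi'|^2-2|\xi-\xi'|^2$. Since $|\xi|^2Z=\frac d2\dot S$ and $\partial_\mu T=TA_{\dot S}T$, the first two terms contribute $2d\tr(A_Z\partial_\mu T)$. Thus
\begin{equation}\label{eq:boost2}
\partial_\mu U-\Bigl(1-\frac2d\Bigr)U=\frac1d\iint|\xi-\xi'|^2\tr\bigl[Z(\xi)t(\xi,\xi')Z(\xi')t(\xi',\xi)\bigr]\frac{d\xi\,d\xi'}{(2\pi)^{2d}} .
\end{equation}

The kernel $t$ depends on $f$ and $q$ only through $Q$. Replacing $Q$ by $Q(\cdot+y)$ multiplies it by $e^{iy\cdot(\xi-\xi')}$. This amounts to replacing $q$ by $q_y=Q(\cdot+y)/f$, and then $T_y-T=R_y(q_y-q)\tilde R$. As $y\to0$ along the $k$-th axis, the difference quotients of $q_y$ converge boundedly almost everywhere to $\omega a_k$. Hence $i(\xi-\xi')_k\,t(\xi,\xi')$ is the kernel obtained by putting $R\,\omega a_k\tilde R$ in place of $T$. Inserting this twice in \eqref{eq:boost2} proves the identity. The bound follows from
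\[
\sum_k|\tr(Ba_kBa_k)|\le\sum_k\|a_kB\|_2^2\le C\kappa^2\|B\|_2^2 .\qedhere
\]
\end{proof}

We return to the scalar operators of Section~\ref{sec:abs}, and write $\la K,B\ra=\tr(K^*B)$.

\begin{corollary}\label{cor:sum}
Each of the functions $F=U$, $F=\tr B$ and $F=\re\la K,B\ra$ satisfies
\[
\bigl|\partial_\mu F-(1-\tfrac2d)F\bigr|\le Cd^{-2/3}\|B\|_2^2 .
\]
\end{corollary}

\begin{proof}
For $U$ this is Lemma~\ref{lem:sum}. Next replace $q$ by $q+\gamma\omega$, with complex $|\gamma|\le\frac12$. Since $\|K\|\le1$, invertibility is preserved, and
\[
B_\gamma=(1-\gamma K)^{-1}B(1-\gamma K)^{-1},\qquad \|B_\gamma\|_2\le4\|B\|_2,\qquad \partial_\gamma U_\gamma=\tr B_\gamma .
\]
Lemma~\ref{lem:sum} and Cauchy's estimate in $\gamma$ give the claim for $\tr B$.

For the last function take the symbol $\diag(S,\bar S)$ and the matrix $\diag(q,\bar q)+\gamma\omega\Sigma$, where $\Sigma=\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$. At $\gamma=0$ the roles of $K$ and $B$ are played by $\mathbf K=\diag(K,K^*)$ and $\mathbf B=\diag(B,B^*)$. As before,
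\[
\mathbf B_\gamma=(1-\gamma\mathbf K\Sigma)^{-1}\mathbf B(1-\gamma\Sigma\mathbf K)^{-1},\qquad \partial_\gamma U_\gamma=\tr(\Sigma\mathbf B_\gamma).
\]
So $\partial_\gamma^2U_\gamma=4\re\la K,B\ra$ at $\gamma=0$, and Cauchy's estimate applies again.
\end{proof}

\section{A square function estimate}\label{sec:square}

The operator $B$ is close to $K'$. Precisely, set
\[
\tau(E)=d\,\frac{(1-e^{-2E/d})\,\sigma'(E)}{1-\sigma(E)},\qquad \tau_z=\tau(E-z),\qquad g=d^{-1}\tau_z\,(1-S).
\]
Then $e^{2z/d}Z=\dot S+g$, so
\begin{equation}\label{eq:B}
e^{2z/d}B=K'+K_g .
\end{equation}
The factor $1-S$ in $g$ will cancel one resolvent, up to a boundary term measured by
\[
J(z)=\|\rho^{-1}f^{1/2}S\,\omega^{1/2}\|_2^2+\|\rho^{-1}f^{1/2}\tau_z\,\omega^{1/2}\|_2^2 .
\]
In the appendix we show that $\tau$ is holomorphic for $|\im E|<2$, and that
\begin{gather}
|\tau_z|\le C|S|^{1/2},\qquad \||S|^{-1/2}\tau_zw^{1/2}\|_2^2\le Ce^\mu\W,\label{eq:tau}\\
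J(\mu+i)\le Cd\,e^{\mu/2}\W,\qquad \int_0^1J(\mu+i\eta)\,d\eta\le Cd\,\W.\label{eq:J}
\end{gather}

\begin{lemma}\label{lem:lower}
There is a number $c_*$, independent of $z$, such that for $0<\eta\le1$
\begin{gather*}
|\tr(A_gT)-c_*e^z|\le\frac CdJ,\qquad \|K_g\|_2^2\le\frac{C}{d^2\eta}\bigl(e^\mu\W+J\bigr),\\
\|K_g\|_1\le\frac Cd\Bigl(\bigl(\eta^{-1}e^\mu\W\,|\tr K|\bigr)^{1/2}+J\Bigr).
\end{gather*}
\end{lemma}

\begin{proof}
Insert $1=Q+(1-Q)$ between $\tau_z$ and $S$. This gives
\[
d\,A_g=A_{\tau_z}(1-qA)-L,\qquad L=f^{1/2}\tau_z(1-Q)Sf^{1/2}.
\]
Because $|1-Q|\le\omega$, we have $\|\rho^{-1}L\rho^{-1}\|_1\le J$.

It follows that $d\tr(A_gT)=\tr(A_{\tau_z}q)-\tr(LT)$. By \eqref{eq:dos} and a contour shift, the first trace is a constant multiple of $e^z$. The second is at most $CJ$ by \eqref{eq:res2}. Next,
\[
d\,K_g=Y^t\,|S|^{-1/2}\tau_zw^{1/2}-\omega^{1/2}\tilde R\,L\,R\,\omega^{1/2}.
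\]
By \eqref{eq:tau}, the first term has trace norm at most $C\|Y\|_2(e^\mu\W)^{1/2}$ and Hilbert--Schmidt norm at most $C\|Y\|(e^\mu\W)^{1/2}$. By \eqref{eq:res2}, the second has trace norm at most $CJ$. Its Hilbert--Schmidt norm is at most
\[
\|Y\|\,\bigl\||S|^{-1/2}\tau_z\bigr\|_\infty\,\|\omega^{1/2}Sf^{1/2}\rho^{-1}\|_2\,\|\rho R\,\omega^{1/2}\|\le C\|Y\|J^{1/2}.
\]
Now apply \eqref{eq:res1}.
\end{proof}

Since $K'=Y^t(\dot S/|S|)Y$, Lemmas~\ref{lem:res} and \ref{lem:lower} and \eqref{eq:J} show that on the line $\eta=1$
\begin{equation}\label{eq:top}
|\tr K|+\|K\|_2^2+\|K'\|_1+\|K'\|_2^2+\|K_g\|_1+\|K_g\|_2^2\le Ce^{\mu/2}\W .
\end{equation}

\begin{proposition}\label{prop:square}
If $|\mu|\le M$ and $d\ge d_M$, then
\[
X:=\sup_{0\le\eta\le1}|\tr K(\mu+i\eta)|\le C\W,\qquad \G:=\int_0^1\eta\,\|B(\mu+i\eta)\|_2^2\,d\eta\le C\W .
\]
\end{proposition}

\begin{proof}
Both quantities are finite by continuity. We bound each in terms of the other. All integrals are over $0<\eta<1$. Lemma~\ref{lem:lower} and \eqref{eq:J} give
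\begin{equation}\label{eq:lowint}
\int\|K_g\|_1\,d\eta\le Cd^{-1}(X\W)^{1/2}+C\W,\qquad \int\eta\|K_g\|_2^2\,d\eta\le C\W .
\end{equation}

\emph{Step 1.} The function $\tr B$ is holomorphic, so $\partial_\eta\tr B=i\partial_\mu\tr B$. Corollary~\ref{cor:sum}, \eqref{eq:top} and Gronwall's lemma yield
\[
|\tr B(\mu+i\eta)|\le C\W+Cd^{-2/3}\int_\eta^1\|B(\mu+is)\|_2^2\,ds .
\]
Hence $\int|\tr B|\,d\eta\le C\W+Cd^{-2/3}\G$. Integrate $\tr K'$ down from $\eta=1$, using \eqref{eq:B}, \eqref{eq:top} and \eqref{eq:lowint}. After absorbing the term $(X\W)^{1/2}$ we get
\begin{equation}\label{eq:X}
X\le C\W+Cd^{-2/3}\G .
\end{equation}

\emph{Step 2.} Let $\Theta=\re\la K,B\ra$ and $\Xi=\re\la K,iB\ra$. Since $K$ and $B$ are holomorphic,
\[
2\re\la K',B\ra=\partial_\mu\Theta+\partial_\eta\Xi .
\]
For large $d$ we have $\re e^{2z/d}\ge\frac12$, so \eqref{eq:B} gives $\re\la K',B\ra\ge\frac14\|B\|_2^2-\|K_g\|_2^2$. Multiply by $\eta$ and integrate:
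\begin{equation}\label{eq:G}
\tfrac12\G\le C\W+\int\eta\,\partial_\mu\Theta\,d\eta+\Xi(\mu+i)-\int\Xi\,d\eta .
\end{equation}
Recall that $\|K\|_2^2\le X$. By Corollary~\ref{cor:sum}, the first integral is at most $(X\G)^{1/2}+Cd^{-2/3}\G$. By \eqref{eq:top}, $|\Xi(\mu+i)|\le C\W$. For the last integral, rewrite \eqref{eq:B} as
\[
B=e^{-2\mu/d}(K'+K_g)+(1-e^{2i\eta/d})B .
\]
Here $\re\la K,iK'\ra=\frac12\partial_\eta\|K\|_2^2$ is a total derivative, $|\la K,K_g\ra|\le\|K_g\|_1$, and $|1-e^{2i\eta/d}|\le\eta$. Therefore
\[
\Bigl|\int\Xi\,d\eta\Bigr|\le CX+C\int\|K_g\|_1\,d\eta+(X\G)^{1/2}.
\]
Insert these bounds and \eqref{eq:lowint} in \eqref{eq:G}. For large $d$ we obtain $\G\le C(\W+X)$. Together with \eqref{eq:X} this proves the proposition.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:scale}]
Let $y=e^{2z/d}U=\tr(A_{\dot S}T)+\tr(A_gT)$ and $\psi=\varphi-c_*e^z$. Since $\varphi'=-\tr(A_{\dot S}T)$, Corollary~\ref{cor:sum} and Lemma~\ref{lem:lower} give
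\[
y'=y+\E_1,\qquad \psi'=-y+\E_2,\qquad |\E_1|\le Ce^{2\mu/d}\|B\|_2^2,\qquad |\E_2|\le CJ/d .
\]
Put $\chi=\psi+y$. Then
\[
\chi'=\E_1+\E_2,\qquad (e^{-z}\psi)'=e^{-z}(\E_2-\chi).
\]
On the line $\eta=1$ we have $\chi\to0$ as $\mu\to-\infty$. There $|\E_1|+|\E_2|\le Ce^{\mu/4}\W$, by \eqref{eq:B}, \eqref{eq:J} and \eqref{eq:top}. So $|\chi(\mu+i)|\le C\W$ for $\mu\le M$. For $|\mu|\le M$, Proposition~\ref{prop:square} and \eqref{eq:J} now give
\[
\int_0^1|\chi(\mu+i\eta)|\,d\eta\le C\W+\int_0^1\eta\,(|\E_1|+|\E_2|)\,d\eta\le C\W .
\]
Integrate $(e^{-z}\psi)'$ along the polygon with vertices $0$, $i$, $\mu+i$, $\mu$. The result is $|e^{-\mu}\varphi(\mu)-\varphi(0)|\le C\W$. Lemma~\ref{lem:count} and the bound $X\le C\W$ complete the proof.
\end{proof}

\section{The gain from the boundary}\label{sec:gain}

In this section constants without a subscript are absolute. Let $\zeta=(1+e^{3E/4})^{-1}$, and define
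\[
D(\Omega)=\frac1\varpi\int_{\R^d}|\check\zeta(u)|^2\,|\Omega\setminus(\Omega+u)|\,du,\qquad v(t)=|\{x:\dist(x,\partial\Omega)<t\}| .
\]

\begin{theorem}\label{thm:gain}
There is an absolute $c>0$, and for every $L\ge1$ there is a $d_L$, with the following property. If $d\ge d_L$ and
\begin{equation}\label{eq:layer}
v(t)\le L\,D(\Omega)\,t\,e^{Lt}\qquad\text{for all }t>0,
\end{equation}
then $n(1;\id_\Omega\sigma(E)\id_\Omega)\le\varpi\bigl(|\Omega|-c\,D(\Omega)\bigr)$.
\end{theorem}

\begin{proof}
Write $D=D(\Omega)>0$. If $\kappa\ge4L$, then \eqref{eq:layer} gives
\begin{equation}\label{eq:Wsmall}
\W=\frac{\varpi\kappa}2\int_0^\infty v(t)e^{-\kappa t/2}\,dt\le8L\,d^{-1/6}\varpi D .
\end{equation}
We compare with the homogeneous symbol $h=e^{-3E/4}\in L^1+L^2$ and the compact operator $H=f^{1/2}h\,f^{1/2}$. The deficit in Berezin's bound is
\[
\Delta(s)=3\varpi|\Omega|s^{-1/3}-\tr(H-s)_+ .
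\]
Let $\Phi(s)=s^2/(1+s)$. By \eqref{eq:dos}, and since $\Phi(t)=\int_0^\infty\Phi''(s)(t-s)_+\,ds$,
\begin{equation}\label{eq:Phi}
\int_0^\infty\Phi''(s)\Delta(s)\,ds=\varpi|\Omega|\int\Phi(e^{-3E/4})e^E\,dE-\tr\Phi(H).
\end{equation}

\emph{Step 1: the deficit is large on average.} Suppose first that $h$ is bounded and integrable, and let $\zeta=h/(1+h)$. Then
\[
\frac H{1+H}=f^{1/2}\zeta^{1/2}\bigl(1-\zeta^{1/2}(1-f)\zeta^{1/2}\bigr)^{-1}\zeta^{1/2}f^{1/2}\ge f^{1/2}\bigl(\zeta+\zeta(1-f)\zeta\bigr)f^{1/2}.
\]
Since $\Phi(s)=s-s/(1+s)$, this gives
\[
\tr\Phi(H)\le\int f\,dx\int\Phi(h)\frac{d\xi}{(2\pi)^d}-\iint f(x)(1-f(y))|\check\zeta(x-y)|^2\,dx\,dy .
\]
Apply this to $h\,\id_{\{1/r<h<r\}}$ and let $r\to\infty$ to obtain it for our $h$. Replacing $f$ by $\id_\Omega$ costs at most $C\varpi\int w\le C\W$. So by \eqref{eq:Phi},
\begin{equation}\label{eq:big}
\int_0^\infty\Phi''(s)\Delta(s)\,ds\ge\varpi D-C\W .
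\end{equation}

\emph{Step 2: an upper bound for each $s$.} Let $\chi=\min(m_-,1)$ and $\Pi=\id_{\{h>s\}}$. Use $\chi\Pi\chi$ as a trial density matrix. The symbol $h=(2|\xi|^2/d)^{-3d/8}$ is convex in $|\xi|^2$, so
\[
h(\xi+\xi')\ge h(\xi)\Bigl(1-\frac{3d}{8}\,\frac{2\xi\cdot\xi'+|\xi'|^2}{|\xi|^2}\Bigr).
\]
As $f=1$ on the support of $\chi$ and $|\hat\chi|^2$ is even,
\[
\tr(H-s)_+\ge\int\chi^2\int_{h>s}(h-s)\frac{d\xi}{(2\pi)^d}-\frac{3d}8\int|\nabla\chi|^2\int_{h>s}\frac{h}{|\xi|^2}\frac{d\xi}{(2\pi)^d}.
\]
By \eqref{eq:dos}, the first $\xi$-integral equals $3\varpi s^{-1/3}$. The second, including its factor $3d/8$, is at most $C\varpi s^{-1/3+8/(3d)}$. Moreover $|\Omega|-\int\chi^2+\int|\nabla\chi|^2\le2v(1)$. Hence
\begin{equation}\label{eq:crude}
\Delta(s)\le C_L\,\varpi D\,(s^{-1/3}+s^{-1/6})\qquad\text{for all }s>0 .
\end{equation}

\emph{Step 3: comparison with $\N(0)$.} Let $x=\varpi|\Omega|-\N(0)$ and $s_\pm=e^{\pm3M/4}$. Since $\sigma(E-\mu)\le e^{3\mu/4}h$, Theorem~\ref{thm:scale} gives, for $s=e^{-3\mu/4}\in[s_-,s_+]$,
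\[
n(s;H)\ge\N(\mu)\ge s^{-4/3}\bigl(\varpi|\Omega|-x-C_M\W\bigr).
\]
Integrating from $s$ to $s_+$ yields $\Delta(s)\le\Delta(s_+)+3s^{-1/3}(x+C_M\W)_+$. We use \eqref{eq:crude} for $\Delta(s_+)$ and for $s\notin[s_-,s_+]$. Since $\Phi''(s)=2(1+s)^{-3}$, \eqref{eq:big} implies
\[
\varpi D-C\W\le C\,(x+C_M\W)_++C_Le^{-M/8}\varpi D .
\]
Choose $M$, depending on $L$, so that the last term is at most $\varpi D/4$. Then choose $d_L\ge d_M$ so large that the terms with $\W$ are negligible, by \eqref{eq:Wsmall}. We obtain $x\ge c\,\varpi D$. This proves the theorem, because $n(1;\id_\Omega\sigma(E)\id_\Omega)\le\N(0)$.
\end{proof}

\section{Convex and Lipschitz wells}\label{sec:convex}

For $h=\sigma(E)$ or $h=\zeta$ let $k_h(u_1)=\int|\check h(u_1,u')|^2\,du'$. The one-dimensional Sobolev inequality, rotation invariance and \eqref{eq:dos} give
\begin{equation}\label{eq:marg}
\sup k_h\le\frac12\int\Bigl(1+\frac{|\xi|^2}d\Bigr)h^2\frac{d\xi}{(2\pi)^d}\le C\varpi,\qquad \int k_h\ge c\varpi .
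\end{equation}
In particular, $k_\zeta$ has mass at least $c\varpi$ on a set $\{|u_1|\ge c\}$.

We also use a formula of Matheron, extended in \cite{Ga} to sets of finite perimeter. For convex or Lipschitz $\Omega$ with outer normal $\nu$,
\begin{equation}\label{eq:cov}
\lim_{t\downarrow0}t^{-1}|\Omega\setminus(\Omega+tu)|=\frac12\int_{\partial\Omega}|u\cdot\nu| .
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:poly}]
Rescale so that $\lambda=d/2$, and let $\delta=|\partial\Omega|/|\Omega|$. By Lemma~\ref{lem:jensen} it suffices to show that
\[
n(1;\id_\Omega\sigma(E)\id_\Omega)\le\varpi|\Omega|(1-c\min\{1,\delta\}).
\]
By the Brunn--Minkowski inequality, $u\mapsto|\Omega\cap(\Omega+u)|$ is log-concave. So \eqref{eq:cov} and Jensen's inequality give
\[
\frac{|\Omega\cap(\Omega+u)|}{|\Omega|}\le\exp\Bigl(-\frac1{2|\Omega|}\int_{\partial\Omega}|u\cdot\nu|\Bigr)\le\frac1{|\partial\Omega|}\int_{\partial\Omega}e^{-\delta|u\cdot\nu|/2}.
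\]
Integrate this against the radial functions $|\check h|^2$ and use \eqref{eq:marg}. We find
\begin{gather*}
\|\id_\Omega\sigma(E)\id_\Omega\|_2^2\le|\Omega|\int k_\sigma\,e^{-\delta|u_1|/2}\,du_1\le C\varpi|\Omega|/\delta,\\
D(\Omega)\ge\frac{|\Omega|}\varpi\int k_\zeta\,(1-e^{-\delta|u_1|/2})\,du_1\ge c\,|\Omega|\min\{1,\delta\}.
\end{gather*}
The first bound shows that the count is at most $\varpi|\Omega|/2$ if $\delta\ge\delta_0$, for an absolute $\delta_0\ge1$.

Let $\delta<\delta_0$. The inner layer of width $t$ has volume at most $t|\partial\Omega|$, since the perimeter is monotone on convex sets. Concavity of $t\mapsto|\Omega+tB_1^d|^{1/d}$ gives $|\Omega+tB_1^d|\le|\Omega|e^{\delta t}$. Hence $v(t)\le2|\partial\Omega|\,t\,e^{\delta_0t}$, while $D(\Omega)\ge c|\partial\Omega|/\delta_0$. So \eqref{eq:layer} holds with an absolute $L$, and Theorem~\ref{thm:gain} finishes the proof.
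\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lip}]
The rescaled set is $r\Omega$ with $r=(2\lambda/d)^{1/2}$. Fatou's lemma, \eqref{eq:cov} and \eqref{eq:marg} give $D(r\Omega)\ge c\,r^{d-1}|\partial\Omega|$ for large $r$, with $c$ absolute.

The Minkowski content of a Lipschitz boundary equals its area \cite[3.2.39]{Fe}, so $v_\Omega(t)/t\to2|\partial\Omega|$ as $t\downarrow0$. Also $v_\Omega(t)\le C_\Omega(1+t)^d$. For large $r$ it follows that
\[
v_{r\Omega}(t)=r^dv_\Omega(t/r)\le3r^{d-1}|\partial\Omega|\,t\,e^t\qquad\text{for all }t>0 .
\]
Thus \eqref{eq:layer} holds with an absolute $L$. Apply Theorem~\ref{thm:gain} and Lemma~\ref{lem:jensen}.
\end{proof}

\appendix
\section{Auxiliary bounds}

\begin{proof}[Proof of \eqref{eq:tau}]
In the strip $|\im E|\le2$ the quantities $|\sigma|$ and $|\sigma'|$ are bounded by $C\min(e^{-\re E/4},e^{-5\re E/4})$, and $|\sigma|$ is comparable to this minimum. Off the real axis $\sigma$ is not real. So $1-\sigma$ has only the simple zero $E=0$, and
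\[
|1-\sigma|\ge c\min(|E|,1)\max(1,|\sigma|).
\]
Moreover $d\,|1-e^{-2E/d}|\le2|E|e^{|E|/20}$. Hence $\tau$ is holomorphic, and
\[
|\tau(E)|\le Ce^{|E|/16}\min(1,|\sigma(E)|).
\]
This gives $|\tau|\le C|\sigma|^{1/2}$. It also shows that $|\tau|$ and $|\tau|^2/|\sigma|$ are integrable against $e^{\re E}$ on horizontal lines, uniformly in $d$. Now \eqref{eq:dos} implies \eqref{eq:tau}.
\end{proof}

\begin{proof}[Proof of \eqref{eq:J}]
Let $h=S$ or $h=\tau_z$. By Cauchy's estimate, the first two derivatives of $h$ in $E$ obey the same bounds as above. We have
\[
|\nabla_\xi h|^2=2d\,e^{-2E/d}|\partial_Eh|^2,\qquad |\Delta_\xi h|\le2d\,e^{-2E/d}\bigl(|\partial_E^2h|+|\partial_Eh|\bigr).
\]
So Plancherel's theorem and \eqref{eq:dos} give
\begin{equation}\label{eq:mom}
\int|u|^{2j}|\check h(u)|^2\,du\le Cd^{\,j}\varpi e^{\mu/2},\qquad j=0,1,2 .
\end{equation}
We must estimate
\[
\iint\frac{f(x)\,\omega(y)}{\omega(x)+\eta}\,|\check h(x-y)|^2\,dx\,dy .
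\]

Where $\omega(y)\le4\eta^{-1/4}\omega(x)$, the fraction is at most $4\eta^{-3/4}w(x)^{1/2}$. This region contributes at most $C\eta^{-3/4}e^{\mu/2}\W$.

In the remaining region put $b=\omega^{1/2}$. Then $b(y)>2b(x)$, so the fraction is at most $4\eta^{-1}|b(y)-b(x)|^2$. Since $\log\omega$ is $\kappa$-Lipschitz, we also have $|x-y|\ge r:=\kappa^{-1}\log(4\eta^{-1/4})$. Now use
\[
\int|b(x+u)-b(x)|^2\,dx\le\int|u\cdot\nabla b|^2\,dx,\qquad \int|\nabla b|^2\,dx\le\kappa^2\int w\,dx,
\]
and the fact that $\check h$ is radial. By \eqref{eq:mom}, this region contributes at most
\[
\frac{4\kappa^2}{\eta}\int w\,dx\;\cdot\frac1d\int_{|u|\ge r}|u|^2|\check h(u)|^2\,du\le\frac{C\kappa^2}\eta\min\Bigl(1,\frac d{r^2}\Bigr)e^{\mu/2}\W .
\]
At $\eta=1$ this gives the first bound in \eqref{eq:J}. The second follows from
\[
\int_0^1\min\Bigl(1,\frac d{r^2}\Bigr)\frac{d\eta}\eta\le4\kappa\int_0^\infty\min\Bigl(1,\frac d{r^2}\Bigr)dr=8\kappa\sqrt d
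\]
and $\kappa^3\sqrt d=d$.
\end{proof}

\end{document}
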